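# A Picard theorem for the free skew field: centralizers have genus at most one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to isomorphism, all centralizers and all commutative subfields of the free skew field over an arbitrary field. The non-constant commutative subfields are exactly the function fields of curves of genus 0 or 1 with a rational point. The genus bound comes from comparing Riemann–Roch for a pair of vector bundles on the spectral curve with the strengthened Hanna Neumann inequality. Every curve of genus one is realized by a formula in free variables that specializes to the rank two commuting difference operators of Krichever and Novikov.

## 1. Introduction

Let $k$ be any field and $m\ge2$. Let $F$ be the free skew field on $x_1,\dots,x_m$, that is, the universal skew field of fractions of $k\langle x_1,\dots,x_m\rangle$. All subfields contain $k$, and all embeddings are $k$-linear. We ask which fields occur as centralizers, or more generally as commutative subfields, of $F$.

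### Previous results

- Bergman [B69] proved that the centralizer of a non-scalar element of the free algebra is isomorphic to $k[t]$.
- Miasnikov and Myasnikov [MM] recently proved that in a free group algebra it is isomorphic to $k[t]$ or $k[t,t^{-1}]$.
- Cohn [C78] proved that the centralizer of a non-scalar element of $F$ is commutative, and conjectured that it is isomorphic to $k(t)$. See also [S, p. 183] and [Lo, p. 329].
- Derksen and Volčič [DV] refuted Cohn's conjecture for $\operatorname{char}k\ne2$ by finding an element with a non-rational centralizer.

This left open which curves occur. To my knowledge, no upper bound on the genus was known.

### New results

By a *function field* we mean a finitely generated extension of $k$ of transcendence degree one in which $k$ is algebraically closed. Its genus is $\dim_kH^1(C,\mathcal O_C)$, where $C$ is its regular projective model.

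**Theorem A.** *For a commutative field $K\supsetneq k$, the following are equivalent.*

1. *$K$ embeds in $F$.*
2. *$K$ is isomorphic to the centralizer of an element of $F\setminus k$.*
3. *$K$ is a function field of genus $0$ or $1$ with a $k$-rational place.*

For perfect $k$, these fields are $k(t)$ and the function fields of the elliptic curves over $k$. So noncommutative rational functions obey the same restriction that Picard's theorem imposes on meromorphic functions on $\mathbb C$. Here is a sample consequence.

**Corollary B.** *Let $d\ge1$ be invertible in $k$. The equation $u^d+v^d=1$ has a solution in $F$ with $u\notin k$ if and only if $d\le3$.*

The existence part of Theorem A rests on the following identity.

**Theorem C.** *Let $a_1,a_2,a_3,a_4,a_6\in k$ and $h(t)=t^3+a_2t^2+a_4t+a_6$. Let $x,y$ be elements of any $k$-algebra such that $c=yx-xy$ is invertible. Put*
$$\chi=c^{-1}\big(y^2+a_1xy+a_3y-h(x)\big),$$
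$$U=\chi^2+a_1\chi-a_2-x-c^{-1}xc,\qquad V=\chi U-x\chi+y .$$
*Then $UV=VU$ and $V^2+a_1UV+a_3V=h(U)$.*

The main new result is the genus bound. The existence of a non-rational centralizer is due to [DV]. On the existence side, we give one formula that realizes every admissible curve of genus one as a full centralizer, in every characteristic.

### Method

Krichever and Novikov [KN] study a commutative ring of difference operators through vector bundles on its spectral curve. In their one-point construction, the shift acts by modifying a bundle at a single point. This is their discrete dynamics of Tyurin parameters.

We transfer the use of bundles on the spectral curve to $F$. Left multiplication by the $x_j$ replaces the shift, and right multiplication by a centralizer $K$ replaces the spectral parameter. We obtain two bundles of some rank $n$ on the curve of $K$, and a map between them that degenerates at a single $F$-valued point.

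If the curve has genus $g$, Serre duality then gives at least $n^2(g-1)+n$ independent quadratic relations in $F$ (§§4–5). The Hanna Neumann inequality allows at most $(n-1)^2$ such relations (§3). Hence $g\le1$.

Theorem C specializes to the genus one, rank two formula of [KN] (§6).

### Quoted results

We use Riemann–Roch and Serre duality on curves, and the following three theorems.

Let $G$ be the free group on $x_1,\dots,x_m$. Fix a bi-invariant total order on $G$ in which elements of larger exponent sum are smaller. Let $\widehat F=k((G))$ be the Malcev–Neumann skew field of series with well-ordered support. For $a\neq 0$, its *value* $\nu(a)\in G$ is the least element of its support.

**(Q1)** (Lewin [Le].) The skew subfield of $\widehat F$ generated by $k$ and the $x_j$ is $F$.

A *pencil* $M$ over a field $L\supseteq k$ consists of two $L$-spaces $M_1,M_0$ and linear maps $\theta_0,\dots,\theta_m:M_1\to M_0$. Subpencils and quotients are defined componentwise. For finite-dimensional $M$ put
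$$\delta_L(M)=\dim_LM_0-\dim_LM_1,$$
and write $\delta=\delta_k$. Set $x_0=1$ and define a left $F$-linear map
$$\lambda_M:F\otimes_kM_1\to F\otimes_kM_0,\qquad a\otimes e\mapsto\sum_{j=0}^m ax_j\otimes\theta_je .$$

**(Q2)** (Cohn [C95, §6.3]; Fortin–Reutenauer [FR, Theorem 1].) For a finite-dimensional $k$-pencil $M$, the map $\lambda_M$ is injective if and only if $\delta(N)\ge0$ for every subpencil $N\subseteq M$.

**(Q3)** (Friedman [Fr], Mineyev [Mi].) Put $\bar r=\max(\operatorname{rank}-1,0)$. For finitely generated subgroups $\Gamma,\Gamma'\le G$,
$$\sum_{\Gamma'g\Gamma\,\in\,\Gamma'\backslash G/\Gamma}\bar r(\Gamma'\cap g\Gamma g^{-1})\le\bar r(\Gamma)\,\bar r(\Gamma').$$

## 2. The centralizer as a field of Laurent series

In §§2–5 we fix $z\in F\setminus k$ and let $K$ be its centralizer in $F$. After subtracting a scalar and rescaling, we may assume that $\gamma=\nu(z)\ne1$ and that $\gamma$ has coefficient $1$ in $z$.

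The centralizer $H$ of $\gamma$ in $G$ is infinite cyclic and malnormal. Put $\widehat K=k((H))\cong k((t))$. The next lemma is known [B78, C78]. We include a proof for completeness.

**Lemma 1.** *There is $q\in\widehat F$ with $\nu(q)=1$ such that the centralizer of $q^{-1}zq$ in $\widehat F$ is $\widehat K$.*

*Proof.* Write each series as $a=a'+a''$, with $a''$ supported in $H$ and $a'$ supported outside $H$. For $a$ supported on elements $>1$, put
$$\Psi(a)=z(1+a')-(1+a')\gamma(1+a'').$$
The map $\phi(w)=\min(\gamma w,w\gamma)$ is an increasing bijection of $G$. Suppose $d=a-b\ne0$ has value $w$. Then
$$\Psi(a)-\Psi(b)=\gamma d'-d'\gamma-\gamma d''+(\text{terms}>\phi(w)).$$
This series has value $\phi(w)$. Its leading coefficient is that of $d$, up to a sign depending only on $w$.

Suppose that $\Psi$ has no zero. Since $\nu(\Psi(0))>\gamma=\phi(1)$, we have $\rho(a):=\phi^{-1}(\nu(\Psi(a)))>1$ for all $a$. Let $B_a$ be the set of series that agree with $a$ at all elements $<\rho(a)$. If $b\in B_a$, then $B_b\subseteq B_a$. Any chain of such sets has a common point, obtained by splicing initial segments. By Zorn's lemma, some $B_a$ is minimal. But adding a suitable scalar multiple of the monomial $\rho(a)$ to $a$ cancels the leading term of $\Psi(a)$ and gives a smaller set. This is a contradiction.

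So $\Psi(a)=0$ for some $a$. With $q=1+a'$, the element $z_1=q^{-1}zq$ lies in $\widehat K$ and has value $\gamma$. If $b$ commutes with $z_1$, then so does $b'$. If $b'\neq0$, then $\nu(b')$ commutes with $\gamma$, which is impossible. Hence $b\in\widehat K$. ∎

In §§2–3 we conjugate the embedding $F\subset\widehat F$ by $q$. Then $K=F\cap\widehat K$. In particular, $K$ is commutative and $k$ is algebraically closed in $K$.

**Lemma 2.** *The multiplication maps $F\otimes_K\widehat K\to\widehat F$ and $\widehat K\otimes_KF\to\widehat F$ are injective.*

*Proof.* Let $c_i\in\widehat K$ be linearly independent over $K$. Suppose $\sum f_ic_i=0$ is a shortest nontrivial relation with $f_i\in F$. We may assume $f_1=1$. The relation $\sum[z,f_i]c_i=0$ is shorter, so all $f_i$ lie in $K$. This is a contradiction. The other side is symmetric. ∎

## 3. An upper bound for quadratic relations

**Lemma 3.** *For finite nonempty sets $S,T\subset G/H$,*
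$$\sum_{w\in G}\max\big(|wS\cap T|-1,\,0\big)\le(|S|-1)(|T|-1).$$

*Proof.* It suffices to bound the sum over an arbitrary finite set $X\subset G$. Choose a normal subgroup $G_0$ of finite index such that $X$ injects into $G/G_0$.

For $s=gH$ put $\gamma_s=g\gamma g^{-1}$. By malnormality, distinct cosets give non-commuting elements. By ping-pong on the Cayley tree, sufficiently high powers of finitely many pairwise non-commuting elements of $G$ are free generators of the subgroup they generate. So for a large multiple $N$ of $[G:G_0]$, the groups
$$\Gamma_S=\langle\gamma_s^N:s\in S\rangle,\qquad\Gamma_T=\langle\gamma_t^N:t\in T\rangle$$
are free on the displayed generators. Both lie in $G_0$, so the elements of $X$ represent distinct double cosets $\Gamma_Tw\Gamma_S$.

The group $\Gamma_T\cap w\Gamma_Sw^{-1}$ contains the free factor $\langle\gamma_t^N:t\in wS\cap T\rangle$ of $\Gamma_T$, and therefore retracts onto it. Its rank is thus at least $|wS\cap T|$. Now apply (Q3). ∎

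**Proposition 4.** *Let $\mathcal A\subset F$ be a right $K$-subspace of dimension $r\ge1$, and let $\mathcal B\subset F$ be a left $K$-subspace of dimension $s\ge1$. The kernel of the multiplication map $\mathcal A\otimes_K\mathcal B\to F$ has dimension at most $(r-1)(s-1)$ over $k$.*

*Proof.* By Lemma 2, the spaces $\widehat{\mathcal A}=\mathcal A\widehat K$ and $\widehat{\mathcal B}=\widehat K\mathcal B$ have dimensions $r$ and $s$ over $\widehat K$. It therefore suffices to bound the kernel of $\widehat{\mathcal A}\otimes_{\widehat K}\widehat{\mathcal B}\to\widehat F$.

We first find a basis $p_1,\dots,p_r$ of $\widehat{\mathcal A}$ whose values $g_i=\nu(p_i)$ lie in distinct cosets $g_iH$. Suppose $p_1,\dots,p_i$ have been chosen, with $i<r$. Put $\Sigma=g_1H\cup\dots\cup g_iH$. Truncation of series to $\Sigma$ is a right $\widehat K$-linear map onto an $i$-dimensional space. It is injective on the span of $p_1,\dots,p_i$, because every nonzero element of that span has its value in $\Sigma$. So it is bijective on that span. Hence $\widehat{\mathcal A}$ contains a nonzero element with zero truncation, and we take it as $p_{i+1}$.

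Similarly, choose a basis $q_1,\dots,q_s$ of $\widehat{\mathcal B}$ whose values $g'_j$ lie in distinct cosets $Hg_j'$.

Give a triple $(i,\eta,j)$, with $\eta\in H$, the weight $g_i\eta g_j'\in G$. Order the triples by weight, breaking ties lexicographically by $(i,j)$. Call a triple *exceptional* if some larger triple has the same weight.

Put $S=\{g_j'^{-1}H\}$ and $T=\{g_iH\}$. The number of triples of weight $w$ is $|wS\cap T|$. By Lemma 3, there are at most $(r-1)(s-1)$ exceptional triples.

Write a tensor as $\sum p_i\otimes c_{ij}q_j$ with $c_{ij}\in\widehat K$. Its coordinate at $(i,\eta,j)$ is the coefficient of $\eta$ in $c_{ij}$. Suppose the tensor is nonzero and $\sum p_ic_{ij}q_j=0$. Then the least value of the nonzero summands is attained at least twice. So the least triple with a nonzero coordinate is exceptional. Thus the exceptional coordinates define an injective $k$-linear map on the kernel. ∎

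## 4. The pencil of a centralizer

Define a pencil $\mathbf F$ by
$$\mathbf F_0=F,\qquad\mathbf F_1=\Big\{(f_0,\dots,f_m)\in F^{m+1}:\sum_jx_jf_j=0\Big\},$$
with the coordinate projections as the maps $\theta_j$. Right multiplication by a nonzero element of $F$ is an automorphism of this $k$-pencil. In particular, $\mathbf F$ is a pencil over $K$ and over $L=k(z)$.

For any pencil $M$ write $Q(M)=\operatorname{coker}\lambda_M$. A nonzero subpencil $M\subseteq\mathbf F$ has $M_0\ne0$. Multiplication $F\otimes_kM_0\to F$ kills the image of $\lambda_M$, so it induces a surjection
$$\mu_M:Q(M)\to F.$$

**Lemma 5.** *Every nonzero finite-dimensional $k$-subpencil of $\mathbf F$ has $\delta\ge1$. Call it a* tree *if $\delta=1$. Then:*

*(a) $\mu_T$ is bijective for every tree $T$.*

*(b) If $T,T'$ are trees and $T_0\cap T_0'\ne0$, then $T+T'$ is a tree.*

*(c) Every finite subset of $F$ lies in $T_0$ for some tree $T$.*

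*Proof.* Let $M$ be a minimal nonzero finite-dimensional subpencil with $\delta(M)\le0$. Then $\delta(M)=0$, since otherwise we could shrink $M_1$. By (Q2), $\lambda_M$ is injective, hence bijective. This contradicts the surjectivity of $\mu_M$.

For (a), (Q2) now gives $\dim_FQ(T)=1$. Part (b) follows from $\delta(T+T')+\delta(T\cap T')=2$.

For (c), let $F'$ be the set of $f\in F$ such that $1,f\in T_0$ for some tree $T$. It contains $k$, by the tree with $T_0=k$ and $T_1=0$. It contains $x_j$: take $T_0=k+kx_j$, with $T_1$ spanned by the relation $x_0\cdot x_j-x_j\cdot1=0$.

If $T$ works for $f$ and $T'$ works for $f'\neq0$, then $T+T'$ works for $f\pm f'$, the tree $Tf'+T'$ works for $ff'$, and $T'f'^{-1}$ works for $f'^{-1}$. Hence $F'=F$, and (c) follows from (b). ∎

For a finite-dimensional $k$-subpencil $N$ of an $L$-pencil, put $N^{(d)}=\sum_{0\le i<d}Nz^i$. Each component of $Nk[z]$ is a free $k[z]$-module of finite rank. Counting by degree gives
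$$\delta(N^{(d)})=d\,\delta_L(NL)+O(1).\tag{1}$$

Call a pencil *nonnegative over* a given field if all its finite-dimensional subpencils over that field have $\delta\ge0$.

**Lemma 6.** *An $L$-pencil is nonnegative over $L$ if and only if it is nonnegative over $k$. In that case its map $\lambda$ is injective.*

*Proof.* Every finite-dimensional $L$-subpencil has the form $NL$. So (1) shows that nonnegativity over $k$ implies nonnegativity over $L$.

Conversely, suppose $N$ is a minimal finite-dimensional $k$-subpencil with $\delta(N)<0$. Then every nonzero quotient of $N$ has $\delta<0$. Each $N^{(d+1)}/N^{(d)}$ is a quotient of $N$. It is nonzero, because no nonzero finite-dimensional $k$-subspace of an $L$-space is stable under $z$. Hence $\delta(N^{(d)})\le-d$, and (1) gives $\delta_L(NL)<0$.

The last assertion follows from (Q2) by taking a directed union. ∎

In particular, $\mathbf F$ is nonnegative over $L$. Call a nonzero finite-dimensional $L$-subpencil of $\mathbf F$ *balanced* if $\delta_L=0$.

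**Proposition 7.** *There is a balanced pencil $A$ contained in every balanced pencil. It is stable under $K$, and $[K:L]<\infty$. The sequence*
$$0\to F\otimes_kA_1\xrightarrow{\lambda}F\otimes_kA_0\to F\to0\tag{2}$$
*is exact. The only $K$-subpencils of $A$ with $\delta_K\le0$ are $0$ and $A$.*

*Proof.* Let $T$ be a tree with $1,z\in T_0$. By Lemma 5(b), every $T^{(d)}$ is a tree. So $TL$ is balanced by (1). Moreover, $TL$ is the directed union of the trees $T^{(d)}p(z)^{-1}$ with $0\ne p\in k[t]$. Hence $\mu_{TL}$ is bijective.

Now let $M$ be any balanced pencil. By Lemma 5(c), we can choose $T$ as above with $M_0\subseteq T_0L$. Since $\delta_L(M+TL)\ge0$, we have $M\subseteq TL$. The quotient $TL/M$ is nonnegative over $L$, because $\delta_L(M)=0$. By Lemma 6 and the snake lemma, $Q(M)\to Q(TL)$ is injective. Therefore $\mu_M$ is bijective.

Let $M,M'$ be balanced. The nonnegative numbers $\delta_L(M+M')$ and $\delta_L(M\cap M')$ add up to zero, so both vanish. If $M\cap M'=0$, then $M\oplus M'$ is balanced and $\dim_FQ(M\oplus M')=2$. This contradicts the previous paragraph. So $M\cap M'$ is balanced.

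It follows that a balanced pencil $A$ of least dimension lies in all the others. For $f\in K^\times$, the pencil $Af$ is balanced of the same dimension, so $Af=A$. Thus $A_0$ is a nonzero $K$-space of finite dimension over $L$, and $[K:L]<\infty$.

Exactness of (2) follows from Lemma 6 and the bijectivity of $\mu_A$. The last assertion follows from nonnegativity and the minimality of $A$. ∎

So $K$ is a function field. The inclusion $K\subset k((t))$ gives it a rational place.

## 5. Bundles on the spectral curve

Let $C$ be the regular projective model of $K$ and $g$ its genus. Let $\omega$ be its dualizing sheaf, with generic fibre $\Omega$. Put $n=\dim_KA_0=\dim_KA_1$.

A *lattice* in a finite-dimensional $K$-space is a coherent subsheaf of full rank of the corresponding constant sheaf on $C$. It is a vector bundle. A *model* of $A$ is a pair of lattices $E_i\subset A_i$ with $\theta_jE_1\subseteq E_0$ for all $j$. Models exist, since we can choose $E_1$ and then take $E_0$ large.

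The next proof uses elementary modifications in the manner of Langton [La].

**Lemma 8.** *There is a model with $e:=\deg E_0-\deg E_1\ge1$ such that*
$$0\to F\otimes_kE_1\xrightarrow{\lambda}F\otimes_kE_0\to\underline F\to0\tag{3}$$
*is an exact sequence of quasi-coherent sheaves. Here $\underline F$ is the constant sheaf, on which $\mathcal O_C$ acts by right multiplication.*

*Proof.* For any model and any sufficiently ample divisor $D$, the spaces $H^0(E_i(D))$ form a nonzero $k$-subpencil of $\mathbf F$. By Riemann–Roch it has $\delta=e$. So $e\ge1$ by Lemma 5. Choose a model with $e$ minimal.

Let $p$ be a closed point, and regard the fibre $\bar E=(E_1|_p,E_0|_p)$ as a $k$-pencil. It has $\delta=0$. Suppose it has a subpencil with $\delta<0$.

The identity $\delta(N+N')+\delta(N\cap N')=\delta(N)+\delta(N')$ shows that there is a largest subpencil $N$ among those minimizing $\delta$. It is preserved by all automorphisms of $\bar E$, so it is a subpencil over the residue field of $p$. Its preimage in $(E_1,E_0)$ is a model with degree difference $e+\delta(N)<e$. This is a contradiction.

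By (Q2), $\lambda$ is therefore bijective on every closed fibre. It is injective as a map of sheaves, by (2). By the snake lemma, a uniformizer at $p$ acts bijectively on the stalk at $p$ of its cokernel. So every stalk of the cokernel equals the generic stalk, which is $F$ by (2). ∎

**Proposition 9.** *There is a left $K$-subspace $\mathcal B\subset F$ of dimension $n$ such that the kernel of the multiplication map $A_0\otimes_K\mathcal B\to F$ has dimension at least $n^2(g-1)+n$ over $k$.*

*Proof.* Fix a model as in Lemma 8.

**Step 1: a pairing.** Let $W$ be a finite-dimensional $K$-space and $\mathcal G\subset W$ a lattice. Tensoring (3) with $\mathcal G$ gives an exact sequence of left $F$-spaces
$$F\otimes_kH^0(E_0\otimes\mathcal G)\to F\otimes_KW\xrightarrow{\partial}F\otimes_kH^1(E_1\otimes\mathcal G)\xrightarrow{\lambda}F\otimes_kH^1(E_0\otimes\mathcal G).\tag{4}$$

Given a $K$-linear map $\sigma:A_1\otimes_KW\to\Omega$, choose $\mathcal G$ so small that $\sigma(E_1\otimes\mathcal G)\subseteq\omega$. By Serre duality, $\sigma$ defines a $k$-linear functional on $H^1(E_1\otimes\mathcal G)$. For $\xi\in F\otimes_KW$, apply this functional to the second factor of $\partial\xi$. Call the result $\langle\xi,\sigma\rangle\in F$.

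Connecting maps are natural, and any two lattices contain a third. So the pairing does not depend on $\mathcal G$, and it is natural with respect to $K$-linear maps of $W$. It is left $F$-linear in $\xi$ and $k$-linear in $\sigma$.

Put $B=\operatorname{Hom}_K(A_1,\Omega)$. Taking $W=K$, define
$$\beta:B\to F,\qquad\beta(b)=\langle1,b\rangle .$$
Naturality for the map $K\to W$, $1\mapsto w$, gives
$$\langle a\otimes w,\sigma\rangle=a\,\beta\big(\sigma(\,\cdot\otimes w)\big).\tag{5}$$
For $f\in K$ we have $1\otimes f=f\otimes1$ in $F\otimes_KK$. So (5) gives $\beta(fb)=f\beta(b)$, and $\beta$ is left $K$-linear.

**Step 2: $\beta$ is injective.** Choose a lattice $\mathcal G\subset K$ with $H^0(E_0\otimes\mathcal G)=0$. Then $\partial1\ne0$ by (4). Serre duality shows that $\beta\ne0$.

Let $\tau\in\operatorname{Hom}_K(A_0,\Omega)$. Take $\mathcal G\subset K$ small enough, and pair the equation $\lambda\partial1=0$ with $\tau$. This gives
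$$\sum_j\beta(\tau\theta_j)\,x_j=0.\tag{6}$$

Let $A^\vee$ be the pencil with $A^\vee_1=\operatorname{Hom}_K(A_0,\Omega)$, $A^\vee_0=B$, and maps $\tau\mapsto\tau\theta_j$. Let $\mathbf F'$ be the mirror image of $\mathbf F$, defined by the relation $\sum f_jx_j=0$, with $K$ acting on the left. By (6), the maps $\beta$ and $\tau\mapsto(\beta(\tau\theta_j))_j$ form a morphism of $K$-pencils $A^\vee\to\mathbf F'$.

The anti-automorphism of $F$ fixing the $x_j$ identifies $\mathbf F'$ with $\mathbf F$ as a $k$-pencil. By Lemmas 5 and 6, $\mathbf F'$ is nonnegative over $L$, hence over $K$. Since $\delta_K(A^\vee)=0$, the kernel $N$ of our morphism has $\delta_K(N)\le0$.

The annihilator $N^\perp$ is a subpencil of $A$, and $\delta_K(N^\perp)=\delta_K(N)$. By Proposition 7, $N^\perp$ is $0$ or $A$. The first case would mean $\beta=0$. So $N=0$, and $\mathcal B=\beta(B)$ has dimension $n$.

**Step 3: global sections are relations.** Take $W=B$ and $\mathcal G=E_1^*\otimes\omega$, and let $\sigma$ be evaluation. By (5), $\langle a\otimes b,\sigma\rangle=a\beta(b)$. By (4), this map vanishes on
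$$H^0(E_0\otimes E_1^*\otimes\omega)\subset A_0\otimes_KB\cong A_0\otimes_K\mathcal B.$$
The bundle here has rank $n^2$ and degree $ne+n^2(2g-2)$. By Riemann–Roch, its space of sections has dimension at least $ne+n^2(g-1)$. Finally, $e\ge1$. ∎

**Theorem 10.** *The centralizer $K$ has genus $g\le1$. If $g=1$, then $n\ge3$.*

*Proof.* Propositions 4 and 9 give
$$n^2(g-1)+n\le(n-1)^2 .$$
Since $n\ge1$, this is impossible for $g\ge2$. For $g=1$ it fails when $n=1$ or $n=2$. ∎

## 6. The universal elliptic pair

*Proof of Theorem C.* Put
$$f=c\chi,\quad x'=c^{-1}xc,\quad y'=c^{-1}yc,\quad\psi=\chi+a_1,\quad w=x\chi-y .$$
Then $V=\chi U-w$ and
$$\chi\psi=x+x'+U+a_2.\tag{7}$$
Let $D$ be the derivation $[\chi,\cdot\,]$. By (7), $Dx+Dx'+DU=0$.

Computing $c^{-1}[f,x]$ and $c^{-1}[f,y]$ from $f=y^2+a_1xy+a_3y-h(x)$ gives
$$\chi x-x'\chi=y+y'+a_1x'+a_3,$$
$$\psi y-y'\chi=x^2+x'x+x'^2+a_2(x+x')+a_4 .$$
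The first equation says that $y'=Dx+w-x'\psi-a_3$. Substitute this and $y=x\chi-w$ into the second. Its left side becomes $(x+x')\chi\psi-\psi w-w\chi+a_3\chi$. Using (7), we obtain
$$\psi w+w\chi=xx'+xU+x'U+a_3\chi-a_4.\tag{8}$$
Applying $D$ to (8) gives
$$[\chi\psi,w]=(Dx)x'-x\,Dx-(DU)U+x'DU.\tag{9}$$

The expressions for $V,y,y'$ in terms of $w$ give
$$[V,U]=(DU)U-[w,U],\qquad[y,x]=x\,Dx-[w,x],$$
$$[y',x']=[Dx,x']+[w,x']-x'Dx'.$$
By (7) and (9),
$$[V,U]+[y,x]-[y',x']=x'(Dx+Dx'+DU)=0 .$$
But $[y',x']=c^{-1}[y,x]c=c=[y,x]$. Hence $UV=VU$.

Next, (7) and (8) give
$$
\begin{aligned}
y\psi+\chi(V+a_1U+a_3)&=x\chi\psi+\chi\psi U-(\psi w+w\chi)+a_3\chi\\
&=x^2+xU+U^2+a_2(x+U)+a_4 .
\end{aligned}\tag{10}
$$
Apply the map $t\mapsto xt-tU$ to (10). The right side becomes $h(x)-h(U)$. On the left, use $x\chi-\chi U=y-V$, $xy\chi=yx\chi-f$ and $UV=VU$. The left side becomes
$$y(y-V)-f+a_1xy-a_1yU+(y-V)(V+a_1U+a_3),$$
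which equals $h(x)-(V^2+a_1UV+a_3V)$. Comparing the two sides proves the theorem. ∎

**Relation to the Krichever–Novikov operator.** Take $a_1=a_2=a_3=0$, and let $\wp$ satisfy $\wp'^2=4h(\wp)$. Let $T$ be the shift in a discrete variable $i$, and let $\gamma_i,s_i$ be generic sequences. Put
$$\Delta_i=\wp(\gamma_{i+1})-\wp(\gamma_i),\qquad\eta_i=-\tfrac12s_i\wp'(\gamma_i),$$
$$x=\wp(\gamma_i),\qquad y=\eta_i+\Delta_{i-1}T .$$
Then $c=\Delta_{i-1}\Delta_iT$ and $\chi=T+v_i+c_iT^{-1}$, where
$$v_{i+1}=\frac{\eta_i+\eta_{i+1}}{\Delta_i},\qquad c_{i+1}=\frac{(s_i^2-1)\wp'(\gamma_i)^2}{4\Delta_{i-1}\Delta_i}.$$
We get $U=\chi^2-\wp(\gamma_i)-\wp(\gamma_{i-1})$. This is the rank two operator of [KN], up to the sign of $c_i$ as printed there.

Taking instead $y=d/dx$ gives $c=1$ and $U=(y^2-h(x))^2-2x$. For $h=t^3+a_6$ this is Dixmier's operator [D].

## 7. Proof of Theorem A and Corollary B

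We use one standard fact. Let $K$ be a function field with a rational place, and let $k\subsetneq K_0\subseteq K$. Then $K_0$ is a function field with a rational place, and $g(K_0)\le g(K)$.

For $K/K_0$ separable, this is the Riemann–Hurwitz formula. In general, $K/k$ is separable because it has a rational place. So the separable closure of $K_0$ in $K$ is $kK^q$ for a power $q$ of the characteristic. This is a constant field extension of $K^q\cong K$, so its genus is at most $g(K)$. Riemann–Hurwitz then applies to $kK^q/K_0$.

**(2)⇒(1)** is clear.

**(1)⇒(3).** A commutative subfield other than $k$ lies in the centralizer of any of its non-scalar elements. Apply Proposition 7, Theorem 10 and the fact above.

**(3)⇒(2).** In genus $0$ the field is $k(t)$. Take $z=x_1$. The relation $x_0\cdot x_1-x_1\cdot1=0$ gives a balanced pencil $M$ with $M_0=k(x_1)$. By Proposition 7, the centralizer of $x_1$ is $k(x_1)$.

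In genus $1$, Riemann–Roch shows that the field is defined by a Weierstrass equation. Apply Theorem C to this equation, with $x=x_1$ and $y=x_2$.

The exponent sum of $\nu(a)$ defines a degree function on $F$ that extends the total degree of polynomials. We have $\deg c=2$, $\deg\chi=1$ and $\deg(c^{-1}xc)=1$. So $\deg U=2$, and $U$ is transcendental over $k$. Hence $K_0=k(U,V)$ is isomorphic to the given field.

It remains to show that $K_0$ is the whole centralizer $K$ of $U$. The identities
$$x-x\cdot1=0,\qquad(V-\chi U)+x\chi-y=0$$
and (10) give three elements of $\mathbf F_1$:
$$(x,\,-1,\,0),\qquad(V-\chi U,\ \chi,\ -1),$$
$$\big(\chi(V+a_1U+a_3)-U^2-a_2U-a_4,\ \ -x-U-a_2,\ \ \psi\big).$$
Any further coordinates are zero. All entries lie in $M_0=K_0+xK_0+\chi K_0$.

These three elements are right linearly independent over $K_0$. The first two clearly are. A dependence involving the third would give $\psi\in K_0$ from the last coordinate, and then $x\in K_0$ from the middle one. Then $y=x\chi-\chi U+V$ would lie in $K_0$, contradicting $xy\ne yx$.

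Let $M_1$ be their $K_0$-span. By nonnegativity of $\mathbf F$, the pencil $M$ is balanced over $k(U)$. So it contains $A$, and
$$n\,[K:K_0]=\dim_{K_0}A_0\le3 .$$
Since $g(K)\ge g(K_0)=1$, Theorem 10 gives $n\ge3$. Hence $K=K_0$. This proves Theorem A. ∎

*Proof of Corollary B.* Suppose $u\notin k$ and $u^d+v^d=1$. Then $u^d\notin k$, and $u,v$ both lie in the centralizer of $u^d$, which is commutative. So $k(u,v)$ is the function field of the Fermat curve of degree $d$. This curve is smooth, has the rational point $(1,0)$, and has genus $(d-1)(d-2)/2$. By Theorem A, its function field embeds in $F$ exactly when $d\le3$. ∎

**Remark.** Klep and Volčič [KV] record the open question whether a nonconstant element of $F$ can satisfy two algebraically independent eigenvalue relations on matrices of all large sizes. By Abel's theorem, a centralizer of genus at least two would be a natural source of such relations. Theorem A excludes this source, but we do not claim to settle that question.
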